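# Cube-root fluctuation bounds for non-solvable $t$-PNG models via exact geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We replace each nucleation of the $t$-PNG model by a random bounded cluster of points. For the resulting growth models we know of no exact distributional formula, no explicit stationary measure, and no last passage representation in an independent environment. For every $t\in(0,1)$ and every cluster law, we prove that the height at distance $s$ is within $s^{1/3}$ of its limit shape, up to a power of $\log s$. The key is a system of exact geodesics whose law changes by only a bounded factor when a particle is inserted. We also obtain the wandering bound $s^{2/3}$, a diffusive bound on increments, and local convergence at a polynomial rate.

## 1. Introduction

### 1.1. Background

The longest increasing chain of Poisson points in a square of side $s$ has length about $2s$, with fluctuations of order $s^{1/3}$ [5]. This length is the height of the polynuclear growth (PNG) model. The Kardar–Parisi–Zhang (KPZ) conjecture predicts that the exponent $1/3$ survives local changes of the growth rule.

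Aggarwal, Borodin and Wheeler [1] found a change that keeps the model solvable, the $t$-PNG model. Drillick and Lin [15] set out to study it without formulas and obtained its shape theorem. They also identified the main obstacle: for $t>0$, the height is not a last passage time in an independent environment.

The proofs of cube-root bounds known to us use exact formulas, an explicit stationary measure, or an exact variational formula over paths. We prove such a bound for a family of deformations of PNG where none of these is available.

### 1.2. The $t$-PNG model with clusters

Fix $t\in(0,1)$, an integer $W\ge1$, and a probability measure $\nu$ on permutations of size at most $W$. *Nucleations* form a Poisson process of intensity one on $\mathbb R^2$, with independent marks of law $\nu$. A nucleation at $z$ with mark $\pi\in S_w$ is replaced by the $w$ *points* $z+\varepsilon(i,\pi(i))$, $1\le i\le w$, where $\varepsilon$ is infinitesimal.

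Each point emits one line upward and one line to the right. Every ordered pair of points carries an independent *coin*, which shows *pass* with probability $t$ and *stop* otherwise. When the horizontal line of one point meets the vertical line of another, the two lines cross if their coin shows pass. Otherwise both end.

For $p\le q$ coordinatewise, run this rule with the points of the rectangle $[p,q]$. Let $N(p,q)$ be the number of lines leaving through its top side. This is the height at $q$, where the height is zero at $p$ and rises by one across each line. We write
$$N(q)=N(0,q),\qquad \langle (x,y)\rangle=\sqrt{xy}.$$
As in [15], we may add *sources* and *sinks*. These are vertical and horizontal lines entering through the axes, with their own independent coins. We then denote the height by $H$.

The case $W=1$ is the $t$-PNG model. If all marks are identity permutations, we get the $t$-deformation of Hammersley's model with random weights [13].

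The law of the model is invariant under translations and under $(x,y)\mapsto(\lambda x,y/\lambda)$. Reflection in the diagonal and rotation by $180^\circ$ give a point process of the same kind, possibly with another $\nu$.

### 1.3. Statement of main result

Write $\ell=\log s$, with $s\ge3$. Constants $c,C>0$ depend only on $t$ and $\nu$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $Ce^{-\ell^2/C}$.

**Theorem 1.1.** *For every $t\in(0,1)$ and every $\nu$ there is $\gamma\in(0,\infty)$ such that, for all $x,y>0$ with $\sqrt{xy}=s$, w.o.p.*
$$|N(x,y)-\gamma\sqrt{xy}|\le s^{1/3}\ell^C. \tag{1.1}$$
*Moreover, for any deterministic set of at most $s^2$ sources and sinks, w.o.p. every $q\in[0,s]^2$ satisfies*
$$\Big|H(q)-\sup_{p}\big(H(p)+\gamma\langle q-p\rangle\big)\Big|\le s^{1/3}\ell^C, \tag{1.2}$$
*where $p\le q$ ranges over the two nonnegative axes.*

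**Remark 1.2.** In particular $\operatorname{Var}N(s,s)\le Cs^{2/3}\ell^C$. For $W=1$ the fluctuations have order exactly $s^{1/3}$ [1], so no smaller exponent holds for the whole family.

**Remark 1.3.** We expect Tracy–Widom fluctuations for every $\nu$, but we prove neither this nor a matching lower bound. The terms that we estimate in Section 5 have both signs, because the geodesics below can cross.

### 1.4. Geodesics

Condition on the *picture*, by which we mean all the lines of the model.

**Definition 1.4.** The *geodesic* $\Gamma_q$ starts at $q$ and moves down. Whenever it meets a horizontal line, it crosses it with probability $t$. Otherwise it follows that line leftward to the point which emitted it, and continues down from there. We write $\Gamma_q(b)$ for its abscissa at level $b$. Several geodesics move independently until they reach the same point, where they merge.

Section 4 proves three properties, which hold for every fixed set of points.

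**Property 1** (Duality). A second class particle started at $(a,b)$ passes to the left of $q$ with probability $\mathbb P(\Gamma_q(b)>a)$.

**Property 2** (Path formula). The probability of a given route is an explicit multiple of the expectation of $t^{\text{height gain}}$, in a model where certain coins are set to pass.

**Property 3** (Insertion tolerance). Changing $k$ incoming particles changes the probability of any pair of unmerged routes by a factor of at most $C^k$, whatever their length.

**Theorem 1.5.** *W.o.p. the geodesic from $(s,s)$ stays within $s^{2/3}\ell^C$ of the diagonal.*

### 1.5. Diffusive increments and local convergence

The main step toward Theorem 1.1 is the following bound. Put $q(u)=(e^us,e^{-u}s)$.

**Theorem 1.6.** *For $u,u'\in[-1,1]$, w.o.p.*
$$|N(q(u))-N(q(u'))|\le \ell^C\big(1+\sqrt{s|u-u'|}\big).$$

We do not use stationary measures, and we obtain them as a consequence. Let $\mathcal P_p$ be the picture generated by the points of $p+\mathbb R_+^2$.

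**Theorem 1.7.** *There is a random picture $\mathcal P_\infty$ on $\mathbb R^2$, a translation covariant function of the points and coins, such that for all $r\ge1$,*
$$\mathbb P\big(\mathcal P_{(-s,-s)}\ne\mathcal P_\infty\text{ on }[-r,r]^2\big)\le Crs^{-1/3}\ell^C.$$

Other directions follow by scaling. For $W=1$, local convergence to the stationary Poisson model was conjectured in [15] and proved in [6].

### 1.6. Proof idea

Let $\Phi$ be an exponential of the increment in Theorem 1.6. The derivative of $\mathbb E[N(x,y)\Phi]$ in $y$ is the effect of adding a nucleation in the top row. We slide this nucleation down through the other rows. We do the same with a column for the derivative in $x$. Along the hyperbola $xy=s^2$ the bulk terms cancel, and what remains comes from exchanging two nearby nucleations.

Each exchange contributes a sum of signed areas of triangles. By Property 1, an area is controlled by the event that two unmerged geodesics visit the exchange. However, these geodesics live in a configuration with a different number of particles, about whose law we know nothing.

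Property 3 lets us return to the true configuration. It then compares the event with the event that the two geodesics merge at that place. Two geodesics merge at most once, and this gives Theorem 1.6.

An approximate variational formula balances the increment $\sqrt r$ against the curvature $r^2/s$. This produces $r=s^{2/3}$ and the exponent $1/3$.

### 1.7. Literature review

Cator and Groeneboom [12] gave a soft proof of the cube-root law for PNG, and Balázs and Seppäläinen [7] gave one for the asymmetric exclusion process. Kołodziejek, Sorensen and Zeng [19] recently extended this method to many non-solvable recursions. All of these models have product stationary measures. For the solvable stochastic six-vertex model, the full scaling limit is in [2].

Without explicit stationary measures, polynomial improvements of the diffusive bound were obtained for rotationally invariant first passage percolation in [8]; see also [4]. Preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang from December 2026 report convergence to the directed landscape for certain first and last passage models. We know them through the account in [19, §§1.1–1.2]. They concern exact optimization over paths, and for those models their conclusions are stronger than ours. We claim no priority for the general plan of proving diffusive increments first. Our contribution is to carry it out without an exact variational formula.

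The link between $t$-PNG and vertex models is from [1, 15]. The blocking measure argument in Lemma 2.1 goes back to [16], and was applied to $t$-PNG in [6]. Lemma 2.4 is the color-position symmetry [10, 11]. The linear evolution of $t^{-H}$ is a form of the duality in [9]. Bounding the mean by doubling is in the spirit of [3]. Other backward paths for models without a last passage formula appear in [17, 19].

### Outline

Section 2 derives the approximate variational formula. Section 3 proves a square-root bound and controls the gaps between particles. Section 4 establishes the properties of geodesics. Section 5 proves Theorem 1.6, and Section 6 proves the remaining theorems.

We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le\ell^CY$ w.o.p. We may assume that $s$ is large.

## 2. Properties of the colored model

Fix the points of a rectangle. Draw a *row* and a *column* through each point, a column for each source, and a row for each sink. A vertex of this grid is *special* if it is one of the points, and *ordinary* otherwise.

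Say that a vertical edge holds a *particle* if it carries a line, and that a horizontal edge holds a particle if it does not. Particles move up and right and are conserved at vertices. At an ordinary vertex, a lone particle from the left goes straight, while a lone particle from below goes straight on pass and turns on stop. At a special vertex all particles turn.

A *cut* is a down-right curve avoiding the vertices. The rule above makes sense for arbitrary inputs along a cut. Between two faces of a cut, the height changes by the number of particles passed, minus the number of rows passed.

Now let edges carry integer colors, with $\alpha$ entering a vertex from the left and $\beta$ from below. At an ordinary vertex both go straight, unless $\alpha>\beta$ and the coin shows stop, in which case both turn. At a special vertex both turn. Declaring the colors below any threshold to be particles recovers the previous rule.

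It follows that, for every choice of coins, ordered inputs give ordered outputs. One extra input particle remains a single discrepancy, called a *second class particle*. Hence changing $k$ inputs changes each height difference by at most $k$. Adding one point moves at most one particle, so it changes each height by at most one.

We only use corners in $[-10s,10s]^2$. W.o.p. every coordinate strip of width $s^{-2}$ in this square contains at most $\ell^2$ nucleations. Moving the corners by $O(s^{-2})$ therefore changes $N(p,q)$ by $O_\prec(1)$. By a union bound over a mesh, the w.o.p. estimates below hold simultaneously for all corners. A face lying between two lines of one cluster can be replaced by a neighboring location at a cost $O(W)$. We use both facts without further comment.

Take a cut from the top-left to the bottom-right corner, with $n$ edges, faces $p_0,\dots,p_n$, inputs $\sigma\in\{0,1\}^n$ and height $H$. For $i\le j$, let $\sigma^{[i,j]}$ equal $1$ before $p_i$, equal $\sigma$ between $p_i$ and $p_j$, and equal $0$ after $p_j$. Normalize its height $H^{[i,j]}$ to agree with $H$ at $p_i,\dots,p_j$.

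**Lemma 2.1.** *Let $i\le m\le j$ and $k\ge1$, and let $q$ be a face above the cut. Put $A=H^{[i,m]}(q)$ and $B=H^{[m,j]}(q)$. Then $H^{[i,j]}(q)\ge A\vee B$. Except with probability $Ct^{k/2}$, we also have $H^{[i,j]}(q)\le (A\vee B)+k$, and $H^{[i,j]}(q)=A\vee B$ if $|A-B|\ge k$.*

*Proof.* We have $\sigma^{[i,m]}\le\sigma^{[i,j]}\le\sigma^{[m,j]}$. Label each discrepancy between the outer two systems by $1$ if it belongs to the middle one, and by $0$ otherwise. On each cut these labels form a word, initially $0\cdots01\cdots1$.

On a cut through $q$, let $n_1$ count the ones before $q$ and $n_0$ the zeros after $q$. Then
$$H^{[i,j]}(q)=A+n_1=B+n_0,$$
and the word has at least $n_0n_1$ inversions. All the remaining claims hold if $n_0n_1<k$.

Condition on the outer systems. The word can change only at ordinary vertices where two discrepancies meet, and the coins there are still independent. At such a vertex $10$ becomes $01$, while $01$ becomes $10$ with probability $t$. The measure $t^{\text{inversions}}$ is invariant under these moves, and it dominates the initial point mass. So a word with $d$ inversions always has probability at most $t^d$. The number of such words is at most the number of partitions of $d$, which grows subexponentially. Sum over $d\ge k$. ∎

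**Proposition 2.2** (Approximate variational formula). *Let $q$ be the top-right corner. Put $V(m)=H(p_m)+N(p_m,q)$ and $V^*=\max_mV(m)$. Then $H(q)\ge V^*$. For fixed $i\le j$ and $k\ge1$, the following hold except with probability $Cnt^{k/2}$.*

(a) *$H(q)\le V^*+k\log_2(2n)$.*

(b) *If $V(m)\le V^*-2k\log_2(4n)$ for all $m\notin[i,j]$, then $H(q)=H^{[i,j]}(q)$.*

*Proof.* With inputs $\sigma^{[m,m]}$, no line enters $[p_m,q]$. Thus $H^{[m,m]}(q)=V(m)$, and Lemma 2.1 gives the lower bound. Also $H^{[m,m+1]}$ equals $H^{[m,m]}$ or $H^{[m+1,m+1]}$. Merging intervals along a balanced binary tree proves (a). The same two bounds hold for every $H^{[i,j]}$, with the maximum taken over $[i,j]$.

For (b), suppose $i>0$. Neighboring values of $V$ differ by at most two, so
$$H^{[0,i]}(q)\le V^*-k\le H^{[i,n]}(q)-k.$$
Lemma 2.1 gives $H(q)=H^{[i,n]}(q)$. If $j<n$, repeat the argument at $j$. ∎

Parametrize the antidiagonal of a rectangle $[p,q]$ with sides $x,y$ by
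$$z_\kappa=p+\tfrac12\big((1+\kappa)x,(1-\kappa)y\big),\qquad|\kappa|\le1.$$
Then
$$\langle z_\kappa-p\rangle=\langle q-z_\kappa\rangle=\tfrac12\sqrt{1-\kappa^2}\,\langle q-p\rangle. \tag{2.1}$$
Let $M(A)$ be the mean of $N$ over a rectangle of area $A$.

**Corollary 2.3.**

(i) *For $p\le z\le q$ we have $N(p,q)\ge N(p,z)+N(z,q)$.*

(ii) *W.o.p. every rectangle has a* splitting point *$z=z_\kappa$ with $N(p,q)\le N(p,z)+N(z,q)+\ell^C$.*

(iii) *The function $M$ is nondecreasing and concave, and $M(0)=0$.*

*Proof.* For (i) and (ii), condition on the points and on the coins below the cut, and use Proposition 2.2 with $k=\ell^2$.

For (iii), the model started at $(a,0)$ is obtained by filling all inputs to the left of $a$. It therefore has at least as many vertical lines in $[x,x+r]\times\{1\}$ as the model started at $0$, for $x\ge a$. Hence $M(x+r)-M(x)\le M(x+r-a)-M(x-a)$. ∎

**Lemma 2.4.** *Let $p,p'\le q$ lie on a strictly decreasing curve. Then $(N(p,q),N(p',q))$ has the law of $(N(q-p),N(q-p'))$ in the model with rotated marks.*

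*Proof.* Fix the points and a cut through $p,p'$. Color the edges of the cut $1,\dots,n$ in order. The colors define a random matching between the cut and the top and right sides.

The law of this matching is given by the coefficients of a product in the Hecke algebra with $T_i^2=(1-t)T_i+t$. Each ordinary vertex contributes a generator $T_i$, and each special vertex contributes $1$. Apply the anti-automorphism $T_w\mapsto T_{w^{-1}}$ and the automorphism $T_i\mapsto T_{n-i}$. They show that the matching has the same law when the model is run on the rotated grid.

Count the matched pairs that join the right side to the part of the cut after $p$, and subtract the number of rows below $p$. In the original model this is $N(p,q)$. In the rotated model it is the height at the image of $p$. The same holds for $p'$. ∎

## 3. A square-root bound and the gaps

Put $m(r)=M(r^2)$. By superadditivity, $\gamma=\lim m(r)/r=\sup m(r)/r>0$.

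**Proposition 3.1.** *We have $\gamma<\infty$ and $N(p,q)-\gamma\langle q-p\rangle\prec1+\langle q-p\rangle^{1/2}$.*

*Proof.* Process the rows from bottom to top. The line of a point with abscissa $a$ stops at the $G$-th particle to its right, where $\mathbb P(G>j)=t^j$. So the height profile is updated by
$$h(x)\mapsto h(x)+\mathbf 1\{x\ge a,\ h(x)-h(a)<G\}. \tag{3.1}$$
For $x\ge a$, the mean of the new $t^{-h(x)}$ is $t^{-h(x)}+(t^{-1}-1)t^{-h(a)}$. Given the points, $\mathbb Et^{-N}$ is therefore the sum of $(t^{-1}-1)^{\text{length}}$ over increasing chains of points. Grouping by nucleations, for a rectangle of area $A$ we get
$$\mathbb Et^{-N}\le\sum_k\frac{(t^{-W}A)^k}{k!^2}\le e^{C\sqrt A}.$$
Jensen's inequality gives $\gamma<\infty$.

For concentration only, realize $N$ by including the variables $G$ in the marks. The map (3.1) is monotone in $h$ and commutes with adding constants. So adding a nucleation $e$ raises $N$ by an amount $D_eN\in[0,W]$.

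Wu's inequality [21] states that a function $F$ of a Poisson process with intensity $de$ satisfies
$$\operatorname{Ent}(e^F)\le\mathbb E\Big[e^F\int\psi(D_eF)\,de\Big],\qquad\psi(v)=ve^v-e^v+1.$$
Since $\psi(v)\le v(e^v-1)$, we obtain
$$\operatorname{Ent}(e^{\theta N})\le W\theta\,\mathbb E\int D_e(e^{\theta N})\,de=W\theta A\,\partial_A\mathbb Ee^{\theta N}.$$
Thus $U(\theta,A)=\theta^{-1}\log\mathbb Ee^{\theta N}$ satisfies $\partial_\theta U\le WA\,\partial_AU$, with $U(0,A)=M(A)$. Integrate along characteristics and use the concavity of $M$. For $|\theta|\le1$ this gives
$$\log\mathbb Ee^{\theta N}\le\theta M(Ae^{W\theta})\le\theta e^{W\theta}M(A)\le\theta M(A)+C\theta^2M(A).$$
Hence $N-M(A)\prec1+A^{1/4}$.

Corollary 2.3(ii) and (2.1) now give $m(2s)-2m(s)\le s^{1/2}\ell^C$. Here and below, exceptional events are harmless in expectations, because $N$ is at most the number of points. We finish with the identity
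$$\gamma s-m(s)=\sum_{j\ge0}2^{-j-1}\big(m(2^{j+1}s)-2m(2^js)\big). \tag{3.2}$$
∎

By (2.1), every splitting point of a rectangle with $d=\langle q-p\rangle\ge1$ satisfies
$$\kappa\prec d^{-1/4}. \tag{3.3}$$

**Lemma 3.2** (Gaps). *Fix a level $b\in(0,3s]$. W.o.p. every subinterval of $[0,3s]$ of length $\ell^Cs/b$ contains more than $\ell^3$ particles at that level.*

*Proof.* Let $r=\ell^{C_1}$ with $C_1$ large. We first show that, for $q=(d,d)$ with $r\le d\le3s$, w.o.p.
$$N(q+(r,0))-N(q)>\ell^3. \tag{3.4}$$
Put $z_0=0$, and let $z_{j+1}$ be a splitting point of $[z_j,q]$. Stop at the first $j$ with $\langle q-z_j\rangle\le r$. By (3.3), the values $|\kappa|$ have a small sum if $C_1$ is large. So both sides of $[z_j,q]$ are of order $r$, and $j\le C\ell$. Corollary 2.3 gives
$$N(q)\le N(z_j)+N(z_j,q)+j\ell^C,\qquad N(q+(r,0))\ge N(z_j)+N(z_j,q+(r,0)).$$
By Proposition 3.1 the difference is at least $cr-\ell^C\sqrt r$, with $C$ independent of $C_1$. This proves (3.4).

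Now consider an interval $[x,x+3rs/b]\subset[0,3s]$, and put $d=\sqrt{xb}$. If $d\ge r$, scale $(x,b)$ to $(d,d)$ and apply (3.4). If $d<r$, apply Proposition 3.1 at both endpoints, noting that the right one has area at least $s$. A union bound over $O(s)$ such intervals proves the lemma. ∎

## 4. Properties of the geodesics

Fix the points of $[0,3s]^2$ and a level $b$. At the right edge of the square, add a *wall* of infinitely many sources. This changes no height inside the square, and it makes every horizontal line end.

A *state* $\zeta$ is a set of occupied columns at level $b$. It contains all but finitely many wall columns, and no column of a point above $b$. We write $\mathbb E_\zeta$ for the average over the coins above $b$ and over the geodesics. The height $H(x,y)$ counts the particles to the left of $x$ at level $y$. Starting points of geodesics lie on no row or column.

**Lemma 4.1** (Duality). *Let $\zeta$ and $\zeta+a$ be states differing by a particle in column $a$, and let $q$ lie above level $b$. Given the picture of $\zeta$, the second class particle from $a$ passes to the left of $q$ with probability $\mathbb P(\Gamma_q(b)>a\mid\text{picture})$.*

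*Proof.* Given the picture, the coins at vertices where no two lines meet remain independent. Consider a row whose line spans $(z,z')$. A second class particle at $X\in(z,z')$ stays with probability $t$ and jumps to $z'$ otherwise. A particle elsewhere stays. So its new position $X'$ satisfies
$$\mathbb P(X'<x)=\begin{cases}t\,\mathbf 1\{X<x\}+(1-t)\mathbf 1\{X<z\},&z<x<z',\\ \mathbf 1\{X<x\},&\text{otherwise.}\end{cases}$$
This is the step of a geodesic at abscissa $x$. Iterate over the rows. ∎

Fix $q_i=(x_i,y_i)$, $i=1,2,3$, with $x_1<x_2<x_3$, $y_1>y_2>y_3$ and $b<y_2$. Let $0<\theta\le1$, and let $\varphi:\mathbb Z\to(0,\infty)$ be bounded, with
$$e^{-\theta}\le\varphi(n+1)/\varphi(n)\le e^\theta. \tag{4.1}$$
Put
$$F=H(q_2),\qquad\Phi=\varphi\big(H(q_3)-H(q_1)\big).$$
If $q_3$ is below level $b$, we treat $H(q_3)$ as a constant. Write $\Gamma_i=\Gamma_{q_i}$. For $v\ne v'$ define
$$\mu_\zeta(v,v')=\sum_{i<j}\mathbb E_\zeta\big[\Phi;\ \Gamma_i(b)=v,\ \Gamma_j(b)=v'\big],$$
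where the sum runs over the pairs with both $q_i$ and $q_j$ above level $b$.

**Lemma 4.2** (Insertion tolerance). *If the states $\zeta,\eta$ differ in at most $k$ columns, then $\mu_\zeta(v,v')\le C^k\mu_\eta(v,v')$.*

*Proof.* A *route* from $q$ to $(v,b)$ is specified by the points whose horizontal lines the geodesic follows. Let $n$ be their number. The route is possible in a picture exactly when each of these lines extends to the place where the geodesic joins it.

In that case its conditional probability is $(1-t)^nt^{n_{\rm h}}$, where $n_{\rm h}$ counts the horizontal lines crossing its vertical segments. Let $n_{\rm v}$ count the vertical lines crossing its horizontal segments. Follow the route upward, staying just above it and to its left. We cross these $n_{\rm h}+n_{\rm v}$ lines and the $n$ vertical lines of the route's own points. Therefore
$$H(q)-H(v,b)=n+n_{\rm h}+n_{\rm v}.$$

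Now fix two routes, from $q_i$ to $(v,b)$ and from $q_j$ to $(v',b)$, with $n$ and $n'$ points and no point in common. They use different rows. Let $\widetilde{\mathbb E}_\zeta$ refer to the model in which every coin on their horizontal segments is set to pass. Its pictures are exactly those in which both routes are possible. Such a picture has original probability equal to its new probability times $t^{n_{\rm v}+n'_{\rm v}}$. Hence
$$\mathbb E_\zeta[\Phi;\text{ both routes are taken}]=\Big(\frac{1-t}t\Big)^{n+n'}\widetilde{\mathbb E}_\zeta\Big[\Phi\,t^{H(q_i)-H(v,b)+H(q_j)-H(v',b)}\Big]. \tag{4.2}$$

On the right, run $\zeta$ and $\eta$ with the same coins. All heights differ by at most $k$, so the integrands differ by a factor of at most $(e^2t^{-4})^k$. Sum over the routes. ∎

For two configurations built with the same coins, define
$$T(\zeta,\zeta')=\tfrac12\big(F(\zeta')-F(\zeta)\big)\big(\Phi(\zeta)+\Phi(\zeta')\big).$$
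The sum of $T$ around a cycle is, up to orientation, the signed area of the corresponding polygon in the $(F,\Phi)$-plane.

Call two states *adjacent* if they are equal or differ by moving one particle. Three distinct, pairwise adjacent states have one of the forms
$$\{\zeta+a_1,\ \zeta+a_2,\ \zeta+a_3\}\quad\text{or}\quad\{\zeta+a_2+a_3,\ \zeta+a_1+a_3,\ \zeta+a_1+a_2\},$$
where $a_1<a_2<a_3$.

**Lemma 4.3** (Triangles). *In both cases, the sum $\mathcal A$ of $T$ around the triangle satisfies*
$$|\mathbb E\mathcal A|\le C\theta\sum_{v\ne v'\in(a_1,a_3)}\mu_\zeta(v,v').$$

*Proof.* Let $D$ be the union of the rectangles $[0,q_i]$ over those $q_i$ that lie above level $b$. Let $X^j$ be the second class particle of $\zeta+a_j$ relative to $\zeta$, followed until it leaves $D$. The $q_i$ divide the upper-right boundary of $D$ into arcs. A particle that starts to the right of $D$ is assigned to the last arc. Let $\chi_i(X^j)$ indicate that the exit precedes $q_i$.

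**Case 1.** For the first form, the height at $q_i$ in the $j$-th state is $H(q_i)+\chi_i(X^j)$, where $H$ is the height of $\zeta$.

**Case 2.** For the second form, suppose that no two of the $X^j$ merge in $D$. The evolution of $\zeta+a_j+a_k$ contains those of $\zeta+a_j$ and $\zeta+a_k$, so its two extra particles are $X^j$ and $X^k$. The height in the $j$-th state is then
$$H(q_i)+\sum_k\chi_i(X^k)-\chi_i(X^j).$$
Suppose instead that two of them merge in $D$, and consider the first such vertex. The two states that contain exactly one of these two particles coincide from then on, so $\mathcal A=0$. The area computed from the displayed heights also vanishes.

In both cases, $\mathcal A$ is therefore an alternating function of the three exit arcs. This function is determined by the picture of $\zeta$, and by (4.1) it is bounded by $C\theta\Phi(\zeta)$.

Put $\chi_4\equiv1$. The $\chi_i$ form a basis for functions of the arc. So $\mathcal A$ is a combination of the determinants $\det(\chi_i(X^j))_{i\in S,\,j\le3}$ with $|S|=3$. The coefficients depend only on the picture of $\zeta$, and are bounded by $C\theta\Phi(\zeta)$.

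Condition on this picture. The $X^j$ are independent Markov chains until two of them merge. After a merger, an alternating function has mean zero, whether the two chains stay together or continue independently. This is the Karlin–McGregor argument [18], and it applies to the geodesics too. With $\Gamma_4(b)=+\infty$, Lemma 4.1 gives
$$\mathbb E\det\big(\chi_i(X^j)\big)=\det\big(\mathbb P(\Gamma_i(b)>a_j)\big)=\mathbb E\det\big(\mathbf 1\{\Gamma_i(b)>a_j\}\big).$$
The last determinant has absolute value at most one. It vanishes unless one geodesic is in $(a_1,a_2)$ and another is in $(a_2,a_3)$. Multiply by the coefficients and average over the picture. ∎

**Lemma 4.4.** *A closed walk of four adjacent states is a sum of at most four triangles. These involve only columns on which the four states differ.*

*Proof.* If two opposite states are adjacent, use that diagonal. Otherwise, after removing their common part, the states are $\{a,b\},\{a,c\},\{c,d\},\{b,d\}$ in cyclic order. The state $\{a,d\}$ is adjacent to all four. ∎

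Triangles with a repeated state have zero area and can be discarded.

## 5. Diffusive increments

Fix $-1\le u_1<u_2<u_3\le1$, and take $q_i=q(u_i)$. Define $F$ and $\Phi$ as in Section 4, with $H=N$. Write
$$\mathcal E=\theta s\ell^C\,\mathbb E\Phi+Ce^{-\ell^2/C}\sup\varphi,$$
where $C$ may grow from line to line. Call a quantity *negligible* if it is bounded by the second term.

**Proposition 5.1.** *We have $\big|\frac d{du_2}\mathbb E[F\Phi]\big|\le\mathcal E$.*

*Proof.* Let $\omega$ denote the points and coins. For an additional nucleation $e$ of size $w$, let $\omega^{e,i}$ be $\omega$ together with the first $i$ points of $e$ and fresh coins. The order of the points within each mark is fixed but arbitrary. Define
$$I(a,b)=\mathbb E\sum_{i=1}^wT(\omega^{e,i-1},\omega^{e,i}),$$
where $e$ is placed at $(a,b)$ and has a mark of law $\nu$.

Let $G(x,y)=\mathbb E[N(x,y)\Phi]$. By the Mecke formula [20], $G$ is continuously differentiable on $(x_1,x_3)\times(y_3,y_1)$. We claim that
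$$\Big|y_2\,\partial_yG(q_2)-\int_{[0,q_2]}I\Big|\le\mathcal E. \tag{5.1}$$
Reflection in the diagonal then gives the same estimate for $x_2\,\partial_xG(q_2)$, with the same integral. Subtracting proves the proposition.

Put $R(b)=\int_0^{x_2}I(a,b)\,da$. Since $I(a,b)=0$ for $a>x_2$, we may equally integrate over $[0,3s]$. We will see that $R$ is Lipschitz on $(0,y_2)$ except for a jump at $y_3$. Hence
$$y_2R(y_2-)-\int_0^{y_2}R(b)\,db=\int_0^{y_2}bR'(b)\,db+y_3\big(R(y_3+)-R(y_3-)\big). \tag{5.2}$$
Let $\eta$ be the state of $\omega$ at level $b$, and let $n(a,v)$ count its particles in $(a,v)$. For $v\ne v'$ put
$$\Lambda(v,v')=\int_0^{v\wedge v'}t^{\,n(a,\,v\vee v')}\,da,\qquad Q(b)=\mathbb E\sum_{v\ne v'}\mu_\eta(v,v')\Lambda(v,v').$$

**Step 1: $R'$ is an integral of areas.** Raising $e$ from level $b$ to $b+\delta$, without passing $y_3$, changes nothing unless $\omega$ has a nucleation between these levels. Each summand in $I$ is bounded by $\sup\varphi$. So $R$ is Lipschitz on each side of $y_3$.

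By the Mecke formula, $R'(b)$ is an integral over a second nucleation at level $b$. The integrand is the sum defining $I$ with the second nucleation just below, minus that sum with it just above.

Take nucleations $e,e'$ at level $b$, of sizes $w,w'$, with $e$ just below $e'$. Let $\omega_{ij}$ be $\omega$ with the first $i$ points of $e$ and the first $j$ points of $e'$. Let $L(e,e')$ be the sum of $T$ along the boundary
$$(0,0)\to(w,0)\to(w,w')\to(0,w')\to(0,0)$$
of the index rectangle, in unit steps. After integration the first and fourth sides cancel, and the other two give the terms just described. Thus, for almost every $b$,
$$R'(b)=\iint_{a<a'}\mathbb E\big[L(e,e')+L(e',e)\big]\,da\,da',$$
where $a,a'\in[0,3s]$ are the abscissae of $e,e'$.

Let $\mathcal R$ be the event that a line of $e$ reaches $a'$ in one of these configurations. Off $\mathcal R$, the two vertical orders give the same states above $e$ and $e'$. The two loops are then reverses of each other, and they cancel.

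**Step 2: the areas are bounded by $Q$.** Let $J$ be the smallest interval that contains all horizontal lines of $e$ and $e'$ in all these configurations. For $v>a$ and $n=n(a,v)$, we claim that
$$\mathbb P(\mathcal R,\ v\in J\mid\omega)\le C(n+1)^Ct^n. \tag{5.3}$$
Indeed, on this event $(a,v)$ is covered by at most two such lines: one for the part to the left of $a'$ and one for the rest. In its own configuration, each line passes all particles of $\eta$ beneath it, except at most $2W$ that earlier rows removed. So, for some choice of two rows and of at most $4W$ exceptions, at least $n-4W$ specified coins show pass. This proves (5.3).

By (5.3), the event that $\mathcal R$ holds and $J$ contains more than $\ell^3$ particles makes a negligible contribution. So does the failure of Lemma 3.2. In what remains, $a'-a\le\ell^Cs/b$.

Condition on all points, and on all coins up to and including the rows of $e$ and $e'$. Each loop is a sum of at most $W^2$ unit squares. Adding one point moves at most one particle, so the four states at the corners of a unit square form a closed walk of adjacent states. They differ from $\eta$ in at most $4W$ columns, all in $J$. Lemmas 4.4, 4.3 and 4.2 therefore bound the conditional mean of each loop, in absolute value, by
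$$C\theta\sum_{v\ne v'\in J}\mu_\eta(v,v').$$

The quantity $\mu_\eta$ does not depend on $e$, $e'$ or their coins. If $v,v'\in J$, then $a<v\wedge v'$ and $n(a,v\vee v')\le\ell^3$. Apply (5.3) at $v\vee v'$, and integrate first over $a'$ and then over $a$. We get
$$b\,|R'(b)|\le\theta s\ell^C\,Q(b)+\text{negligible}. \tag{5.4}$$

**Step 3: two geodesics merge only once.** Add one nucleation $e$ at $(a,b)$, with $a<v\wedge v'$. With probability at least $t^{\,n(a,v\vee v')+W}$, its top line extends beyond $v\vee v'$. The state $\eta'$ just above $e$ differs from $\eta$ in at most $2W$ columns. So Lemma 4.2 gives $\mu_{\eta'}(v,v')\ge c\,\mu_\eta(v,v')$.

Two geodesics arriving at $v$ and $v'$ both turn onto this line with probability $(1-t)^2$, and then they merge. Sum over the nucleation at which a merger occurs, and use the Mecke formula. This gives
$$c\int_0^{y_2}Q(b)\,db\le\mathbb E\big[\Phi\cdot\#\{i<j:\Gamma_i\text{ and }\Gamma_j\text{ merge}\}\big]\le3\,\mathbb E\Phi.$$
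Together with (5.4), we obtain $\int_0^{y_2}b|R'(b)|\,db\le\mathcal E$.

**Step 4: the boundary terms.** As in (5.3), given $\omega$, the probability that a line of $e$ reaches a fixed abscissa $x$ in some $\omega^{e,i}$ is at most $C(n+1)^Ct^n$, where $n=n(a,x)$. By Lemma 3.2, the integral of this bound over $a<x$ is $O_\prec(s/b)$.

Moving $e$ across the level $y_3$ can change only $N(q_3)$, and only if one of its lines reaches $x_3$. In that case the sum defining $I$ changes by at most $C\theta\Phi(\omega)$. So the jump term in (5.2) is at most $\mathcal E$ in absolute value.

Finally, with $e$ just below level $y_2$, the Mecke formula gives
$$\partial_yG(q_2)=\int_0^{x_2}\mathbb E\big[\big(F(\omega^{e,w})-F(\omega)\big)\Phi(\omega^{e,w})\big]\,da.$$
This integrand and the sum defining $I$ both vanish unless a line of $e$ reaches $x_2$. They always differ by at most $C\theta\Phi(\omega)$. Hence $y_2|\partial_yG(q_2)-R(y_2-)|\le\mathcal E$. With (5.2), this proves (5.1). ∎

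*Proof of Theorem 1.6.* Let $\Delta=N(q_3)-N(q_1)$. By scaling, $\mathbb E\Delta=0$. With $C$ as in Proposition 5.1, put
$$\theta=\big(1+s(u_3-u_1)\ell^C\big)^{-1/2},\qquad K=\ell^2/C,\qquad Y=\pm\theta\Delta,\qquad\Phi=e^{Y\wedge K}.$$
This choice satisfies (4.1). Integrating Proposition 5.1 over $u_2\in(u_1,u_3)$ gives
$$\mathbb E[Y(\Phi-1)]=\mathbb E[Y\Phi]\le\mathbb E\Phi+2C.$$
The variable $Y(\Phi-1)$ is nonnegative, and it is at least $2\Phi$ when $Y\ge3$. Therefore $2(\mathbb E\Phi-e^3)\le\mathbb E\Phi+2C$, so $\mathbb E\Phi$ is bounded. Markov's inequality gives $\mathbb P(Y\ge K)\le C'e^{-K}$ for both signs. ∎

## 6. Proving the cube-root bound

### 6.1. The height

**Lemma 6.1.** *Let $d=\langle q-p\rangle\in[s^{1/2},2s]$, and let $z_0$ be the center of $[p,q]$. Every splitting point satisfies $\kappa\prec d^{-1/3}$, and*
$$N(p,q)-N(p,z_0)-N(z_0,q)\prec d^{1/3}.$$

*Proof.* Scale so that $p=0$ and $q=(d,d)$. By (3.3), we may assume $|\kappa|\le\frac12$. The point $\hat z=z_\kappa/\sqrt{1-\kappa^2}$ lies on the hyperbola through $z_0$, and $\langle\hat z-z_\kappa\rangle$ has order $d\kappa^2$. Superadditivity, Theorem 1.6 and Proposition 3.1 give
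$$N(z_\kappa)\le N(\hat z)-N(z_\kappa,\hat z)\le N(z_0)-cd\kappa^2+O_\prec\big(1+\sqrt{d|\kappa|}\big).$$
By Lemma 2.4, the same argument works from the corner $q$. It gives the same bound for $N(z_\kappa,q)$ in terms of $N(z_0,q)$. At a splitting point we conclude that
$$0\le N(p,q)-N(p,z_0)-N(z_0,q)\le-2cd\kappa^2+O_\prec\big(1+\sqrt{d|\kappa|}\big).$$
Both claims follow. ∎

*Proof of Theorem 1.1.* By scaling, take $q=(s,s)$. Lemma 6.1 gives $m(2s)-2m(s)\le s^{1/3}\ell^C$. By (3.2),
$$0\le\gamma s-\mathbb EN(q)\le s^{1/3}\ell^C. \tag{6.1}$$
It remains to prove concentration.

Split $[0,q]$ at a splitting point, split both resulting rectangles, and continue for $\lfloor\frac13\log_2s\rfloor$ generations. By Lemma 6.1 and induction, the rectangles of generation $j$ have sides of order $2^{-j}s$. Their splitting points are within $O_\prec((2^{-j}s)^{2/3})$ of their centers. So w.o.p. all the final rectangles lie in the strip $S$ of locations within $L=s^{2/3}\ell^C$ of the diagonal.

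Let $Z$ be the maximum of $\sum_iN(p_i,p_{i+1})$ over finite increasing sequences from $0$ to $q$ whose rectangles lie in $S$. It depends only on the points in $S$ and the coins between them. Superadditivity gives $Z\le N(q)$. We made at most $s^{1/3}$ splittings, each costing at most $\ell^C$. Thus
$$N(q)-Z\prec s^{1/3}.$$

Let $q'=q(4L/s)$ and $v=q'-q$. The strips $S$ and $S+v$ are disjoint. So the analogous variable $Z'$ for $N(v,q')$ is an independent copy of $Z$. Theorem 1.6 gives $N(0,q)-N(0,q')\prec\sqrt L$. Together with Lemma 2.4, it also gives $N(0,q')-N(v,q')\prec\sqrt L$. Hence
$$Z-Z'\prec s^{1/3}.$$
By independence, $Z$ is within $O_\prec(s^{1/3})$ of its median. So $N(q)$ is within $O_\prec(s^{1/3})$ of a constant, and hence of its mean. With (6.1), this proves (1.1).

For rectangles with $\langle q-p\rangle\le s^{1/2}$, Proposition 3.1 already gives an error below $s^{1/3}$. So, simultaneously for all corners,
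$$N(p,q)-\gamma\langle q-p\rangle\prec s^{1/3}. \tag{6.2}$$
Apply Proposition 2.2(a) to the cut along the axes, with $k=\ell^2$, and take a union bound over the faces $q$. Then (6.2) gives (1.2). ∎

### 6.2. Geodesics and local convergence

In this subsection $L=s^{2/3}\ell^C$ with $C$ large, and Proposition 2.2 is used with $k=\ell^2$.

*Proof of Theorem 1.5.* Let $q=(s,s)$, and fix an integer level $b\in[0,s)$. Use the cut that runs down the left side to $(0,b)$ and then along level $b$. By (6.2), its function $V$ satisfies $V^*\ge\gamma s-O_\prec(s^{1/3})$, while at $(a,b)$,
$$V\le\gamma s-\frac{\gamma(a-b)^2}{8s}+O_\prec(s^{1/3}).$$
On the left side, $V$ is at most its value at $(0,b)$.

So Proposition 2.2(b) applies to the window $|a-b|\le L$, to which we add the left side if $b\le L$. It still applies after one particle is added outside this window.

Consequently, w.o.p. a particle added at $b+2L<s$ leaves $H(q)$ unchanged, and one added at $b-2L>0$ raises $H(q)$ by one. Lemma 4.1 gives $|\Gamma_q(b)-b|\le2L$ w.o.p. Take a union bound over $b$ and use the monotonicity of $\Gamma_q$. ∎

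*Proof of Theorem 1.7.* We may assume $r\le s^{1/3}$. Put $B=[-r,r]^2$ and $p_\pm=(-s/2\pm L,-s/2)$. Let $p$ be within $s^{1/3}$ of $(-s',-s')$, where $s\le s'\le2s$.

For $q\in B$, use the cut along the left side of $[p,q]$ and then along level $-s/2$. On this level, the function $z\mapsto\langle z-p\rangle+\langle q-z\rangle$ has second derivative at most $-c/s$. Its maximizer is within $O(s^{1/3})$ of the diagonal.

By (6.2) and Proposition 2.2(b), w.o.p. the heights in $B$ are unchanged if we fill the cut before $p_-$ and empty it after $p_+$. By monotonicity, the particles of $\mathcal P_p$ in $B$ then lie between those of $\mathcal P_{p_-}$ and $\mathcal P_{p_+}$.

The two outer pictures agree in $B$ unless a discrepancy enters through its left or bottom side. Put $y=s/2$ and
$$g(x)=M\big((x+r)(y-r)\big)-M\big((x-r)(y+r)\big).$$
The expected number of entering discrepancies is $g(y-L)-g(y+L)$. By concavity, the slope of $M$ at area $A$ is at most $M(A)/A\le\gamma A^{-1/2}$. The two areas in each value of $g$ differ by $2rL$. So this expectation is at most $CrL/s$.

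Hence any two such pictures $\mathcal P_p$ agree in $B$, except with probability $Crs^{-1/3}\ell^C$. These bounds are summable along $s=2^j$. By the Borel–Cantelli lemma, $\mathcal P_{(-2^j,-2^j)}$ stabilizes on every bounded set, and this defines $\mathcal P_\infty$. Summing the tail gives the stated rate for every $s$. A fixed shift of the starting points gives almost surely the same limit, which proves translation covariance. ∎
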